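\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\CI}{CI}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\adj}{adj}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pp}{{\mathbb P}}
\newcommand{\cc}{{\mathbb C}}
\newcommand\sC{{\mathcal C}}
\newcommand\sD{{\mathcal D}}
\newcommand\sE{{\mathcal E}}
\newcommand\sG{{\mathcal G}}
\newcommand\sH{{\mathcal H}}
\newcommand\sI{{\mathcal I}}
\newcommand\sL{{\mathcal L}}
\newcommand\sN{{\mathcal N}}
\newcommand\sO{{\mathcal O}}
\newcommand\sX{{\mathcal X}}
\newcommand\sY{{\mathcal Y}}
\newcommand\tS{{\widetilde S}}

\begin{document}

\title{Smooth limits of complete intersection space curves:\\ a cubic bound}
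\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $C \subset \pp^3$ be a smooth curve which is a flat limit of complete
intersections of two surfaces of degrees $a \le b$. Peskine asked whether $C$
is itself a complete intersection. In positive characteristic it need not be,
by an example of Mohan Kumar. We prove that in characteristic zero the answer
is yes for every $a$, provided $b \ge 72a^3$. It follows that in this range
the complete intersections form a connected component of the Hilbert scheme of
smooth curves. We also get the corresponding result for smooth limits of
codimension two in $\pp^n$. The proof compares the two-forms on cyclic covers
of a surface of degree $a$ with those on cyclic covers of a suitable limit
surface.
\end{abstract}

\section{Introduction and Main Results}

Let $1\le a \le b$ be integers and let $\HH(a,b)$ be the Hilbert scheme of
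smooth connected curves in $\pp^3$ of degree $ab$ and genus $g$, where
$2g-2=ab(a+b-4)$. It is well known that the complete intersections (c.i.) of
type $(a,b)$ form an irreducible open subset $\CI(a,b)$ of $\HH(a,b)$. A
question of Peskine (cf.\ \cite{BC}, \cite{EH}) asks whether this subset is
also closed, i.e.\ whether a smooth limit of complete intersections is a
complete intersection. Through the Serre correspondence
\begin{equation}\label{serre}
0 \rightarrow \sO_{\pp^3} \rightarrow \sE \rightarrow \sI_C(a+b) \rightarrow 0
\end{equation}
it is tied to the question, raised also by Koll\'ar, whether a family of split
rank $2$ bundles on $\pp^3$ can specialize to an indecomposable bundle. We
prove

\begin{theorem}\label{main}
Suppose the ground field is algebraically closed of characteristic zero and
that
$$ b \ \ge \ 72\,a^3 .$$
Then every smooth curve in $\pp^3$ which is a flat limit of complete
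intersections of type $(a,b)$ is a complete intersection of type $(a,b)$.
Equivalently, $\CI(a,b)$ is a connected component of $\HH(a,b)$.
\end{theorem}

Mohan Kumar \cite{MK} gave a negative answer to Peskine's question in positive
characteristic, and further degenerations of split bundles in positive
characteristic are constructed in \cite{KPR}. In characteristic zero the
question is open. The published positive results known to us are those of
Ellia and Hartshorne \cite{EH}, which concern small values of $a$. See
\cite{Ku} for a reformulation of the problem for the trivial bundle.
Theorem~\ref{main} puts no restriction on $a$, nor on the singularities of the
surfaces which contain the limit curve, and its bound is polynomial and
explicit. It is not a complete answer: we prove nothing in the range
$a \le b < 72a^3$.

Taking linear sections we get

\begin{corollary}\label{higher}
Under the assumptions of Theorem~\ref{main}, every smooth subvariety of
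codimension two in $\pp^n$, $n \ge 3$, which is a flat limit of complete
intersections of type $(a,b)$ is a complete intersection.
\end{corollary}

The idea of the proof is the following. Let $C_t \subset X_t$ be complete
intersections, $\deg X_t=a$, which tend to a smooth curve $C$. If $C$ is not a
c.i., the limit of $X_t$ in $\pp^3$ is reducible or non-reduced. In Section~2
we replace it by another limit $X_0$, which is integral, smooth along $C$, and
birational to a surface $S \supset C$ of degree less than $a$. The
singularities of $X_0$ depend on $b$ and we do not describe them. Instead we
look at the two-forms on cyclic covers branched along the curve. In Section~3
we show by a topological argument that, for each character, at most $a(a-1)^2$
independent forms are lost when we pass from $X_t$ to $X_0$, however large $b$
is. In Section~4 we estimate the number of these forms by Riemann--Roch on a
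resolution of $S$, and we find that there are more of them on $X_0$ than on
$X_t$, which is impossible.

Several of the tools are classical. To degenerate a polarized surface outside
its projective space, so that the linear system acquires base points, is
familiar from Horikawa \cite{Ho}, and to let a curve dictate the limit of the
surface is familiar from Hacking \cite{Hac}. The comparison of the signature
and the Betti numbers of a branched cover is the method of Rokhlin \cite{Ro}
and of Hsiang and Szczarba \cite{HS}. For forms on cyclic covers see
\cite{EV}, and for the lifting of sections by vanishing theorems see
\cite{La}.

\subsection{Notations and terminology}
The scheme $\HH(a,b)$ and its open subset $\CI(a,b)$ are defined over
${\mathbb Q}$. Hence it suffices to prove Theorem~\ref{main} over $\cc$, and we
work over $\cc$ from now on. The case $a=1$ is trivial (see
Lemma~\ref{integral}), so we suppose $a \ge 2$ and $b \ge 72a^3$ throughout.
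We put
$$\beta = a(a-1)^2 .$$
A {\it form} is a homogeneous polynomial in $x_0,\dots,x_3$, while a {\it
two-form} is a rational differential form of degree two. The roundings
$\lfloor D \rfloor$, $\lceil D \rceil$ and the fractional part $\{D\}$ of a
${\mathbb Q}$-divisor are taken coefficientwise, and $\equiv$ is numerical
equivalence. Homology has complex coefficients unless a local system is
indicated. The {\it positive index} of a hermitian form is the largest
dimension of a subspace on which it is positive definite.

We fix a curve $C$ in the closure of $\CI(a,b)$ in $\HH(a,b)$. Since the
general member of $\CI(a,b)$ lies on a smooth surface of degree $a$, there are
a smooth connected affine curve $T$, a point $0 \in T$, a smooth family
$\sC \subset \pp^3 \times T$ with $C_0=C$, and forms $G,F$ of degrees $a,b$
with coefficients in $\sO(T)$, such that $G_0 \neq 0$ and such that
$$X_t := V(G_t) \ \ \text{is smooth and} \ \ C_t=V(G_t,F_t) \qquad
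\text{for } t \neq 0 .$$
We shrink $T$ around $0$ whenever it is convenient. In particular there is a
function $\tau$ on $T$ which vanishes only at $0$ and such that $d\tau$ has no
zeros. Finally $\pp=\pp(1,1,1,1,b)$ is the weighted projective space with
coordinates $x_0,\dots,x_3,\lambda$. The complement of its {\it vertex}
$(0:0:0:0:1)$ is the total space of $\sO_{\pp^3}(b)$, and $\{\lambda=0\}$ is
an ample Cartier divisor which we identify with $\pp^3$.

\section{The limit surface}

In this section we construct the surface $X_0$. We first note that there is
nothing to prove if the limit of $X_t$ in $\pp^3$ is integral.

\begin{lemma}\label{integral}
If the form $G_0$ is irreducible, then $C$ is a c.i.\ of type $(a,b)$.
\end{lemma}

\begin{proof}
The forms of degree $b$ over $\sO(T)$ which vanish on $\sC$ make up a module
of rank $\binom{b-a+3}{3}+1$. It is a direct summand of the module of all
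forms of degree $b$, because the quotient is contained in the torsionfree
module $H^0(\sO_{\sC}(b))$. Hence some form $F'$ of degree $b$ vanishes on $C$
and is not divisible by $G_0$. Then $V(G_0,F')$ is a Cohen--Macaulay curve of
degree $ab$ containing $C$, and so it equals $C$.
\end{proof}

In general we have

\begin{proposition}\label{limit}
After a finite base change there is a normal threefold $\sX$, flat over $T$,
and a finite $T$-morphism $\sX \rightarrow \pp \times T$ with the following
properties.

{\rm (i)} The fiber over $t \neq 0$ is $X_t$, and the divisor of $\lambda$ on
$\sX$ maps isomorphically onto $\sC$. The fiber $X_0$ is integral. There is a
finite set $\Sigma \subset X_0 \setminus C$ outside of which
$\sX \rightarrow T$ is smooth and $f=(x_0:\dots:x_3)$ is a morphism.

{\rm (ii)} $f$ maps $X_0$ birationally to an irreducible component $S$ of
$V(G_0)_{\rm red}$.

{\rm (iii)} For every point $o \notin V(G_0)$ there is a cone
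$Q \subset \pp^3$ of degree $a(a-1)$ with vertex $o$ such that the
normalization of $S \setminus Q$ is smooth, and such that $\lambda$ is a
regular section of $\sO(b)$ on this normalization.
\end{proposition}

Note that $S$ is allowed to be a multiple component of $V(G_0)$.

\begin{proof}
Let $\sG$ be the normalization of $V(G) \subset \pp^3 \times T$. After
extracting a root of $\tau$ we may suppose that the fiber of $\sG$ over $0$ is
reduced (Abhyankar's lemma). Let $Z_1,\dots,Z_r$ be its components and let
$v_1,\dots,v_r$ be the corresponding valuations, so that $v_i(\tau)=1$. We
number them so that $e:=v_1(F)$ is the largest of the $v_i(F)$, where $F$ is
regarded as a section of $\sO(b)$. For $t \neq 0$ we embed $X_t$ in $\pp$ by
putting $\lambda=F/\tau^{e}$. Let $\sX$ be the normalization of the closure of
this family in $\pp \times T$. By construction
\begin{equation}\label{val}
v_1(\lambda)=0 \qquad \text{and} \qquad v_i(\lambda) \le 0 \ \ \text{for all }
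i .
\end{equation}

(i) The Cartier divisor $\sD=\{\lambda=0\}$ of $\sX$ is finite over $V(G)$. A
component of $\sD$ contained in $X_0$ would therefore dominate a component of
$V(G_0)$. Its valuation would be one of the $v_i$, contrary to \eqref{val}.
Hence $\sD$ is irreducible and generically reduced. It has no embedded
components since $\sX$ is normal. So $\sD$ is integral, and the finite
birational morphism from $\sD$ to the smooth surface $\sC$ is an isomorphism.

It follows that $\lambda$ and $\tau$ cut out the smooth curve $C$ on the
threefold $\sX$. Hence $\sX \rightarrow T$ is smooth along $C$. Every
component of $X_0$ meets the connected ample divisor $C$, so $X_0$ is
irreducible. It is generically reduced and without embedded components, hence
integral. Its singular locus does not meet $C$ and is therefore finite. We let
$\Sigma$ consist of the singular points of $X_0$ and the points lying over the
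vertex of $\pp$.

Let $\sX' \subset \sX$ be the complement of the points over the vertex. It is
the normalization of the closure of the graph of the rational section
$\lambda$ of $\sO_{\sG}(b)$. Thus $\sX' \rightarrow \sG$ is an isomorphism
over the open set where $\lambda$ is regular. By \eqref{val} and normality,
this open set contains $\sG \setminus (Z_2 \cup \dots \cup Z_r)$. In
particular $X_0$ maps birationally to $Z_1$. Let $S \subset \pp^3$ be the
image of $Z_1$.

(ii) and (iii). Project from $o$. After shrinking $T$ this gives a finite
morphism $\sG \rightarrow \pp^2 \times T$. Write the discriminant of $G$ with
respect to the projection as $\tau^k\Delta$ with $\Delta_0 \neq 0$, and let
$Q$ be the cone $V(\Delta_0)$. It has degree $a(a-1)$ and does not contain
$S$. Over $\{\Delta \neq 0\}$ the morphism is \'etale where $\tau \neq 0$. It
is also \'etale at the generic points of the $Z_i$, because $v_i(\tau)=1$. By
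purity of the branch locus it is \'etale over all of $\{\Delta \neq 0\}$. Hence
the part $Z^\circ$ of $Z_1$ lying over $S \setminus Q$ is smooth, is disjoint
from $Z_2,\dots,Z_r$, and is finite and unramified over $S \setminus Q$. By
the previous paragraph $\lambda$ is regular on $Z^\circ$, and $Z^\circ$ is an
open subset of $X_0$ which contains $C \setminus Q$. So both (ii) and (iii)
follow once we know that $Z^\circ \rightarrow S \setminus Q$ has degree one.

Suppose the degree is at least two. Since $\deg C=ab>a^3$, B\'ezout's theorem
shows that $C$ lies neither in $Q$ nor in the singular locus of $S$. So a
general point of $C \subset S$ has at least two preimages in $Z^\circ$, only
one of which is on $C \subset X_0$. Hence there is an integral curve
$C' \neq C$ on $X_0$ which dominates $C \subset \pp^3$. A general form of
degree $b$ is a section of $\sO_{X_0}(C)$ with at least $b \cdot ab$ isolated
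zeros on $C'$, whence
$$C \cdot C' \ge ab^2 .$$
To get an upper bound we consider the map
$$df \ : \ \sO_C(b)=\sN_{C/X_0} \longrightarrow \sN_{C/\pp^3} ,$$
which is non-zero because $f$ is unramified on $Z^\circ$. Near a point of $C$,
two local equations of $C \subset \pp^3$ pull back to $\lambda u_1$ and
$\lambda u_2$ on $X_0$, and $df$ is given by $(u_1,u_2)|_C$. Both $u_i$ vanish
on $C'$. Hence $C \cdot C'$ is at most the number $z$ of zeros of $df$,
counted with multiplicity. Now $\sN_{C/\pp^3}$ has degree $(a+b)ab$, so the
cokernel of $df$ modulo torsion is a line bundle of degree $a^2b-z$. This
degree is at least $ab$, since $\sN_{C/\pp^3}(-1)$ is globally generated. We
get $ab^2 \le z \le (a-1)ab$, which is absurd.
\end{proof}

\section{Twisted two-forms on the limit surface}

In this section we compare the square integrable two-forms on cyclic covers of
$X_t$ and of $X_0$.

\begin{definition}\label{defJ}
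Let $Y$ be a smooth projective surface, let $\varphi$ be a non-zero rational
function whose divisor has simple normal crossing support, and let
$0<\theta<1$ be rational. We put
$$J(Y,\theta)=H^0(Y,K_Y-\lfloor \theta \dv \varphi \rfloor) .$$
This is the space of two-forms $\eta$ such that
$v(\eta)+1>\theta\, v(\varphi)$ for the valuation $v$ of every prime divisor
of $Y$. Equivalently, the multivalued two-form $\eta\,\varphi^{-\theta}$ is
square integrable.
\end{definition}

Let $\sY \rightarrow \sX$ be a projective log resolution of $(\sX,X_0)$ which
is an isomorphism outside $\Sigma$ and on which $f$ is a morphism. Let
$Y \subset \sY$ be the strict transform of $X_0$. We choose the coordinate
$x_0$ general, we let $\sH \subset \sX$ be the Weil divisor $\{x_0=0\}$, and
we put
$$\varphi=\lambda/x_0^b , \qquad \text{so that} \qquad
\dv \varphi=\sC-b\sH \ \ \text{on } \sX .$$
On each surface under consideration, $H$ denotes the pullback of the plane
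$\{x_0=0\}$. By Bertini's theorem, and after shrinking $T$, the curve $H$ is
smooth, irreducible and transversal to $C$ on $Y$ (resp.\ to $C_t$ on $X_t$).
Moreover $Y+\dv \varphi$ has simple normal crossing support on $\sY$. On $Y$
we have
\begin{equation}\label{divY}
\dv \varphi = C-bH-M_Y ,
\end{equation}
where $M_Y$ lies over $\Sigma$. The divisor $M_Y$ is effective, because
$1/\varphi$ is regular on $X_0 \setminus C$. We write $J(\theta)=J(Y,\theta)$.

For an integer $d>0$ let $W_d$ be the space of two-forms on $X_0$ which are
restrictions of sections of the reflexive sheaf $\sO_{\sX}(K_{\sX/T}+d\sH)$.
These sections form a finite torsionfree $\sO(T)$-module. Since $X_0=\dv \tau$
is a prime divisor, a section restricts to zero exactly when it is divisible
by $\tau$. Using Kodaira vanishing we get
\begin{equation}\label{wd}
w_d:=\dim W_d=h^0(X_t,K_{X_t}+dH)=\chi(\sO_{X_t})+\tfrac12\,ad(d+a-4) \qquad
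(t \neq 0).
\end{equation}
The main result of the section is

\begin{theorem}\label{compare}
For every integer $d$ with $0<d<b$ we have
$$J(d/b) \subseteq W_d \qquad \text{and} \qquad
\dim W_d/J(d/b) \le \beta .$$
\end{theorem}

The point is that $\beta$ depends neither on $b$ nor on $d$. We need three
lemmas. The first of them gives the inclusion.

\begin{lemma}\label{lift}
$J(\theta) \subseteq W_{\lceil \theta b \rceil}$ for every rational $\theta$
with $0<\theta<1$.
\end{lemma}

\begin{proof}
On $\sY$ let $D=-\lfloor \theta \dv \varphi \rfloor$. Then
$D \sim_{\mathbb Q} \{\theta \dv \varphi\}=\theta\,\sC+D'$, where $\sC$ is nef
and big over $T$, and $D'$ has simple normal crossing support and coefficients
in $[0,1)$. As $T$ is affine, the relative Kawamata--Viehweg theorem
(\cite{KMM}, Thm.\ 1-2-3) gives $H^1(\sY,K_{\sY}+D)=0$. Hence the residue map
$$H^0(\sY,K_{\sY}+Y+D) \longrightarrow H^0(Y,K_Y+D|_Y)$$
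is surjective. The target is $J(\theta)$: the divisor $Y$ is not a component
of $\dv \varphi$, and rounding commutes with restriction to $Y$ by the normal
crossing condition. An element of the source can be written as
$(d\tau/\tau) \wedge \eta$ with $\eta$ a relative two-form. Comparing orders
along the prime divisors of $\sX$ we see that
$\dv \eta \ge -\lceil \theta b \rceil \sH$ on $\sX$. Its residue $\eta|_{X_0}$
therefore belongs to $W_{\lceil \theta b \rceil}$.
\end{proof}

If $\varphi$ is a unit on a complex manifold $U$ and $\zeta \in \cc^*$, we
denote by $\sL_\zeta$ the pullback by $\varphi$ of the rank one local system
on $\cc^*$ with monodromy $\zeta$. If $U$ is a surface and $|\zeta|=1$, then
$H_2(U,\sL_\zeta)$ carries a hermitian intersection form. The following
consequence of Hodge theory is standard.

\begin{lemma}\label{index}
In the situation of Definition~\ref{defJ}, let $U \subset Y$ be a non-empty
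Zariski open set on which $\varphi$ is a unit, and suppose $Y \setminus U$
contains a curve of positive self-intersection. Let
$\zeta=e^{2\pi i\theta}$. Then the positive index of $H_2(U,\sL_\zeta)$ is
$\dim J(Y,\theta)+\dim J(Y,1-\theta)$.
\end{lemma}

\begin{proof}
Let $m$ be the denominator of $\theta$ and let $U' \rightarrow U$ be the
\'etale cyclic cover $y^m=\varphi$. Choose an equivariant smooth projective
compactification $Y'$ of $U'$ which maps to $Y$ and whose boundary is a
divisor. The map $H_2(U') \rightarrow H_2(Y') \simeq H^2(Y')$ respects the
intersection forms, and its image is the orthogonal complement of the classes
of the boundary curves. This image is a Hodge substructure containing
$H^{2,0} \oplus H^{0,2}$, where the form is positive definite. On its
$(1,1)$-part the form is negative definite by the Hodge index theorem, because
on each connected component of $Y'$ the boundary supports a divisor of
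positive square.

Now $H_2(U,\sL_\zeta)$ is an eigenspace of $H_2(U')$, and the two intersection
forms agree up to a positive factor. So its positive index is the sum of the
dimensions of two eigenspaces of $H^{2,0}(Y')$ with conjugate characters. A
two-form is regular on $Y'$ if and only if it is square integrable. Hence
these eigenspaces are $y^{-m\theta}J(Y,\theta)$ and
$y^{-m(1-\theta)}J(Y,1-\theta)$.
\end{proof}

We apply this to the fibers $U_t$ of $\sX \setminus (\sC \cup \sH \cup \Sigma)$
over $T$. Note that $U_0$ is an open subset of $Y$.

\begin{lemma}\label{betti}
Let $t \neq 0$ be close to $0$. For all but finitely many $\zeta$ with
$|\zeta|=1$ there is a linear map
$H_2(U_0,\sL_\zeta) \rightarrow H_2(U_t,\sL_\zeta)$ which respects the
intersection forms and whose cokernel has dimension at most $\beta$.
\end{lemma}

\begin{proof}
Choose loops forming a basis of $H_1(C \setminus H)$, and small tubes around
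$C$ over these loops. These are tori in $U_0$. Let $V \subset U_0$ be a
compact submanifold with boundary, of real dimension four, which contains the
tubes and is a deformation retract of $U_0$. On
$\sX \setminus (\sH \cup \Sigma)$ we lift a real vector field from $T$ to one
which is tangent to $\sC$. For small $t$ its flow gives an orientation
preserving embedding $V \hookrightarrow U_t$. The embedding is compatible with
the local systems $\sL_\zeta$, since $\varphi$ is a unit along the flow lines.
It carries our tubes to tubes over a basis of $H_1(C_t \setminus H)$. It
therefore suffices to prove
\begin{equation}\label{rel}
\dim H_2(U_t,V;\sL_\zeta) \le \beta
\end{equation}
for almost all $\zeta$. These groups are computed by specializing a finite
complex of finite free $\cc[\zeta,\zeta^{-1}]$-modules. By semicontinuity we
only need to prove \eqref{rel} for $\zeta=1$.

By the Gysin sequence, the kernel of
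$H_2(U_t) \rightarrow H_2(X_t \setminus H)$ is spanned by the tubes, and so it
comes from $H_2(V)$. The exact sequence of the pair $(U_t,V)$ then gives
$$\dim H_2(U_t,V) \le b_2(X_t \setminus H)+b_1(U_0) .$$
The complement of a smooth plane section in a smooth surface of degree $a$ has
$b_2=(a-1)^3$. Moreover $b_1(U_0)$ is the sum of $b_1(Y)$ and the number of
independent relations in $H^2(Y)$ between the curves of $Y \setminus U_0$.
These curves are $H$, $C$ and the curves over $\Sigma$. The latter have a
negative definite intersection matrix and are disjoint from $C$, while
$C^2>0$. So there is at most one relation. Finally $H$ is nef and big on $Y$
and is birational to a plane curve of degree at most $a$, whence
$b_1(Y) \le 2g(H) \le (a-1)(a-2)$. Thus $b_1(U_0) \le (a-1)^2$, and
\eqref{rel} follows from $(a-1)^3+(a-1)^2=\beta$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{compare})]
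The inclusion is a case of Lemma~\ref{lift}. By \eqref{divY} we have
$J(\theta)=H^0(Y,K_Y+\lceil \theta(bH+M_Y) \rceil)$ with $M_Y \ge 0$. Hence
$J(\theta)=J(d/b)$ and $\lceil \theta b \rceil=d$ for all rational $\theta$
slightly smaller than $d/b$. We choose such a $\theta$ for which
Lemma~\ref{betti} applies to $\zeta=e^{2\pi i\theta}$, and we put
$d'=\lceil (1-\theta)b \rceil$.

By Lemma~\ref{index} and \eqref{wd}, the positive index of
$H_2(U_t,\sL_\zeta)$ is $w_d+w_{d'}$, while that of $H_2(U_0,\sL_\zeta)$ is
$\dim J(\theta)+\dim J(1-\theta)$. So Lemma~\ref{betti} implies
$$w_d+w_{d'} \le \dim J(\theta)+\dim J(1-\theta)+\beta .$$
Since $\dim J(1-\theta) \le w_{d'}$ by Lemma~\ref{lift}, we get
$w_d-\dim J(\theta) \le \beta$.
\end{proof}

\section{A lower bound of $\dim J(\theta)$}

In this section we suppose that $C$ is not a complete intersection, and we
derive a contradiction. By Lemma~\ref{integral} the surface $S$ has degree
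$s \le a-1$. Let $\tS$ be the minimal resolution of the normalization of $S$,
and let $K$ be its canonical class. The birational morphism $Y \rightarrow S$
factors through $\tS$. We work on $\tS$ rather than on $Y$ because its
invariants are bounded in terms of $a$ alone.

We have seen that $C$ is not contained in the singular locus of $S$. Since $C$
is smooth, its strict transform on $\tS$ is isomorphic to it, and we keep the
notation $C$. From now on all intersection numbers are taken on $\tS$. The
class $(s-4)H-K$ is represented by an effective divisor lying over the
singular locus of $S$. Indeed its non-exceptional part is the conductor, and
the negativity lemma (\cite{KM}, Lem.\ 3.39) takes care of the exceptional
part because $K$ is non-negative on exceptional curves. Hence
\begin{equation}\label{kappa}
\kappa:=(a-4)ab-K \cdot C \ \ge \ (a-s)ab \ \ge \ ab .
\end{equation}
Pushing \eqref{divY} forward to $\tS$ we get
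$$\dv \varphi=C-bH-M , \qquad M=\sum_{i=1}^n m_iE_i , \quad m_i \ge 1 ,$$
with distinct integral curves $E_i$, different from $C$ and $H$. The
adjunction formula and $2g-2=ab(a+b-4)$ give
\begin{equation}\label{CM}
C^2=ab^2+\kappa \qquad \text{and hence} \qquad C \cdot M=\kappa .
\end{equation}

We put $E=\sum E_i$ and
$$d=12a^3 , \qquad \theta=d/b \le 1/6 , \qquad
k_i=\lfloor \theta(m_i-1) \rfloor+1 , \qquad \alpha_i=k_i-\theta m_i ,$$
and we consider the divisors
$$L=dH+\sum k_iE_i \qquad \text{and} \qquad A=\sum \alpha_iE_i .$$
Then
\begin{equation}\label{LA}
-\theta<\alpha_i \le 1-\theta \qquad \text{and} \qquad
L=\theta C+A-\theta \dv \varphi \equiv \theta C+A .
\end{equation}
Theorem~\ref{main} will follow from two opposite estimates of $C \cdot A$.

\begin{proposition}\label{below}
$C \cdot A \ge (1-2\theta)\kappa-\beta$.
\end{proposition}

\begin{proposition}\label{above}
We have
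$$\dim J(\theta) \ \ge \ w_d+\theta\, C \cdot A-\tfrac12\,\theta(1-\theta)\kappa
-(3a^4-a^3) .$$
In particular
$\theta\, C \cdot A \le \tfrac12\,\theta(1-\theta)\kappa+3a^4-a^3$.
\end{proposition}

\begin{proof}[Proof (of Proposition~\ref{below})]
On the generic fiber of $\sX$ there is a two-form with divisor $(a-4)H$.
Multiplying it by a power of $\tau$, and shrinking $T$, we get a relative
two-form $\omega$ on $\sX$ with divisor $(a-4)\sH$. Let $\omega_0$ be its
restriction to $X_0$. On $\tS$ we write
$$\dv \omega_0=(a-4)H-P .$$
The divisor $P$ need not be effective. It does not have $C$ as a component,
and $P \cdot C=\kappa$ by \eqref{kappa}. Let $D$ be the positive part of the
divisor $(P-\lceil \theta M \rceil)|_C$. We regard $D$ as a finite subscheme
of $C \subset \pp^3$.

Put $l=d+a-4$. For every form $R$ of degree $l$, the two-form
$\eta_R=R\,x_0^{-l}\omega_0$ belongs to $W_d$. By Theorem~\ref{compare}, the
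forms $R$ with $\eta_R \in J(\theta)$ make up a subspace of codimension at
most $\beta$. We {\it claim} that they all vanish on $D$. This is clear if $R$
vanishes on $C$. Otherwise $\dv \eta_R=\dv R-dH-P$ on $\tS$, and
$\eta_R \in J(\theta)$ implies $\dv \eta_R \ge -dH-\lceil \theta M \rceil$. So
$\dv R \ge P-\lceil \theta M \rceil$. Restricting to $C$, where $\dv R$ is
effective, we get the claim.

Thus $D$ imposes at most $\beta$ conditions on forms of degree $l$. On the
other hand any finite scheme $D$ imposes at least $\min(\deg D,\,l+1)$
conditions, and $l+1>\beta$. It follows that
$$\kappa-\sum \lceil \theta m_i \rceil\, C \cdot E_i \ \le \ \deg D \ \le \
\beta .$$
Now $\lceil \theta m_i \rceil \le k_i+\theta m_i$. Indeed
$\lceil \theta m_i \rceil=1 \le k_i$ if $\theta m_i \le 1$, and
$\lceil \theta m_i \rceil \le k_i+1$ in any case. Since
$k_i+\theta m_i=\alpha_i+2\theta m_i$ and $C \cdot E_i \ge 0$, we get
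$\kappa-\beta \le C \cdot A+2\theta\kappa$ from \eqref{CM}.
\end{proof}

For Proposition~\ref{above} we need to know that the reduced curve $E$ is
bounded in terms of $a$, although the multiplicities $m_i$ are not.

\begin{lemma}\label{bounds}
The divisor $N=K+3H$ is nef, and with $u=a-1$ we have
$$H \cdot E \le \tfrac32\,au , \qquad E^2 \le a^2u^2 , \qquad
N \cdot E \le au^2(a-2) , \qquad n \le 2u^3+\tfrac32\,au .$$
\end{lemma}

\begin{proof}
If $N$ is not nef, the cone theorem (\cite{KM}, Thm.\ 1.24) gives an integral
curve $\Gamma$ with $N \cdot \Gamma<0$ and $-3 \le K \cdot \Gamma<0$. Then
$H \cdot \Gamma=0$, so $\Gamma$ is exceptional, which contradicts the
minimality of $\tS$. Hence $N$ is nef. Note that $N \cdot H \le s(s-1)$.

Let $Q$ be the cone of Proposition~\ref{limit}(iii) for a general point $o$.
The divisor $M$ is the polar divisor of $\lambda$ on $\tS$, so $E$ is
contained in the pullback of $Q$. This gives
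$$N \cdot E \le au\,N \cdot H \le au \cdot s(s-1) \le au^2(a-2) .$$
The one-dimensional part of the image of $E$ in $\pp^3$ does not depend on
$o$, and it is projected birationally from $o$. Since it lies on $Q$, its
degree is at most $au$. So the $H \cdot E$ distinct points of $H \cap E$ lie
over at most $au$ points of a general plane section of $S$. This section is an
integral curve of degree $s$ with normalization $H$. Counting branches we get
$$H \cdot E \le au+\tfrac12(s-1)(s-2) \le \tfrac32\,au .$$
By the Hodge index theorem $E^2 \le (H \cdot E)^2/s$. This is at most
$a^2u^2$, by the first bound for $H \cdot E$ if $s \le 2$ and by the second if
$s \ge 3$.

At most $H \cdot E$ of the $E_i$ are not exceptional, and there are at most
$b_2(\tS)$ exceptional curves. We have
$p_g(\tS) \le h^0(\omega_S)=\binom{s-1}{3}$ and
$K^2=N^2-6N \cdot H+9s \ge 15s-6s^2$. So Noether's formula gives
$$b_2(\tS)=10-8q(\tS)+12p_g(\tS)-K^2 \le 2s^3-6s^2+7s-2 \le 2u^3 ,$$
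and the bound for $n$ follows.
\end{proof}

\begin{proof}[Proof (of Proposition~\ref{above})]
Let $\adj(E) \subseteq \sO_{\tS}$ be the adjoint ideal of $E$ (\cite{La},
Sect.\ 9.3.E). Its colength is the delta invariant $\delta(E)$. Take a log
resolution of $(\tS,C+H+E)$ on which the strict transform of $E$ is smooth.
For a prime divisor on it, with valuation $v$, let $c_v$ be its coefficient in
the relative canonical divisor. Then a local section $h$ of $\adj(E)$
satisfies $v(h)+c_v \ge v(E)$ for every $v$ which is exceptional over $\tS$.

We {\it claim} that
\begin{equation}\label{incl}
H^0(\tS,\sO(K+L) \otimes \adj(E)) \subseteq J(\theta) .
\end{equation}
Square integrability may be tested on the log resolution. Locally on $\tS$ we
write a section of the left hand side as $h$ times a generator of $\sO(K+L)$.
By \eqref{LA} we must show that
$$v(h)+c_v+1>\theta\, v(C)+v(A)$$
for every $v$. If $v$ is not exceptional over $\tS$, the right hand side is
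less than $1$. If $v$ is exceptional, then $v(h)+c_v+1>v(E)$, and also
$v(h)+c_v+1 \ge v(C)$ because $C$ is smooth. We multiply these inequalities by
$1-\theta$ and $\theta$ and add them. Since $A \le (1-\theta)E$, this proves
the claim.

The divisor $L$ is effective and non-zero, so $H^2(\tS,K+L)=0$. Hence
\eqref{incl} implies $\dim J(\theta) \ge \chi(K+L)-\delta(E)$. By
Riemann--Roch, together with \eqref{kappa}, \eqref{CM} and \eqref{LA},
$$\chi(K+L)=\chi(\sO_{\tS})+\tfrac12\,ad(d+a-4)+\theta\, C \cdot A
-\tfrac12\,\theta(1-\theta)\kappa+\tfrac12\,A \cdot (A+K) .$$
Comparing with \eqref{wd}, we see that it remains to show that
$$\Lambda:=\chi(\sO_{X_t})-\chi(\sO_{\tS})+\delta(E)-\tfrac12\,A \cdot (A+K)$$
is at most $3a^4-a^3$.

Firstly $q(\tS) \le g(H) \le \binom{a-1}{2}$, whence
$$\chi(\sO_{X_t})-\chi(\sO_{\tS}) \le \binom{a-1}{3}+\binom{a-1}{2} \le
\frac{a^3}{6} .$$
Secondly the genus formula gives
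$\delta(E) \le \frac12(E^2+K \cdot E)+n \le \frac12(E^2+N \cdot E)+n$. Thirdly
$|\alpha_i| \le 1$, and $-E_i^2 \le 2+K \cdot E_i \le 2+N \cdot E_i$ by
adjunction. Therefore
$$|A^2| \le \sum_{i,j}|E_i \cdot E_j| \le E^2+2N \cdot E+4n
\qquad \text{and} \qquad |A \cdot K| \le N \cdot E+3H \cdot E .$$
Adding up and using Lemma~\ref{bounds} we get
\begin{align*}
\Lambda &\le \tfrac16\,a^3+E^2+2N \cdot E+3n+\tfrac32\,H \cdot E \\
&\le \tfrac16\,a^3+a^2u^2+2au^2(a-2)+6u^3+\tfrac{27}{4}\,au \\
&= 3a^4-\tfrac{23}{6}\,a^3-\tfrac14\,a^2+\tfrac{29}{4}\,a-6 ,
\end{align*}
which is at most $3a^4-a^3$ for $a \ge 2$. The last assertion of the
proposition follows because $\dim J(\theta) \le w_d$ by
Theorem~\ref{compare}.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{main})]
Suppose $C$ is not a complete intersection. Combining Propositions~\ref{below}
and \ref{above} we get
$$\tfrac12\,(1-3\theta)\,\theta\kappa \ \le \ \theta\beta+3a^4-a^3 \ < \
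3a^4 .$$
But $1-3\theta \ge 1/2$, and $\theta\kappa \ge \theta ab=ad=12a^4$ by
\eqref{kappa}. So the left hand side is at least $3a^4$, a contradiction.
\end{proof}

\begin{proof}[Proof (of Corollary~\ref{higher})]
We use induction on $n$, the case $n=3$ being Theorem~\ref{main}. Let
$Z \subset \pp^n$, $n \ge 4$, be the limit. A general hyperplane section $Z'$
of $Z$ is smooth and is a flat limit of complete intersections of type
$(a,b)$. So it is a c.i., and $H^1(\sI_{Z'/\pp^{n-1}}(v))=0$ for all $v$.
Hence $H^1(\sI_Z(v-1)) \rightarrow H^1(\sI_Z(v))$ is surjective for all $v$.
These groups vanish for $v<0$, and therefore for all $v$. It follows that the
two equations of $Z'$ lift to equations of $Z$. They define a complete
intersection of degree $ab$ which contains $Z$, and which is thus equal to
$Z$.
\end{proof}

\begin{remark}
{\rm (i)} In terms of \eqref{serre}, Theorem~\ref{main} has the following
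consequence. Let $\sE$ be a rank $2$ bundle on $\pp^3 \times T$ with
$\sE_t \simeq \sO(a) \oplus \sO(b)$ for $t \neq 0$, where $b \ge 72a^3$. If
some section of $\sE$ restricts to a section of $\sE_0$ whose zero scheme is a
smooth curve $C$, then $\sE_0$ splits. Indeed $C$ is a c.i., and
$\Ext^1(\sI_C(a+b),\sO_{\pp^3}) \simeq H^0(\sO_C)$ is spanned by the class of
the Koszul complex.

{\rm (ii)} The exponent $3$ comes from two places. The proof of
Proposition~\ref{below} needs $d+a-3>\beta$, and $\beta$ is essentially the
second Betti number of a surface of degree $a$. The final step needs $ad$ to
dominate $\Lambda$. We have not tried to optimize the constant $72$.
\end{remark}

\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}
{\small

\bibitem{BC} E. Ballico, C. Ciliberto (eds.). Algebraic Curves and Projective
Geometry, Proceedings (Trento, 1988). {\em Lecture Notes in Math.} Vol. 1389,
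Springer--Verlag (1989).

\bibitem{EH} Ph. Ellia, R. Hartshorne. Smooth specializations of space curves:
questions and examples, in {\em Commutative Algebra and Algebraic Geometry
(Ferrara)}, Lecture Notes in Pure and Appl. Math. 206, Dekker (1999), 53--79.

\bibitem{EV} H. Esnault, E. Viehweg. Lectures on Vanishing Theorems. {\em DMV
Seminar} 20, Birkh\"auser (1992).

\bibitem{Hac} P. Hacking. Compact moduli of plane curves. {\em Duke Math. J.}
124 (2004), 213--257.

\bibitem{Ho} E. Horikawa. On deformations of quintic surfaces. {\em Invent.
Math.} 31 (1975), 43--85.

\bibitem{HS} W. C. Hsiang, R. H. Szczarba. On embedding surfaces in
four-manifolds. {\em Proc. Sympos. Pure Math.} 22 (1971), 97--103.

\bibitem{KMM} Y. Kawamata, K. Matsuda, K. Matsuki. Introduction to the minimal
model problem. {\em Adv. Stud. Pure Math.} 10 (1987), 283--360.

\bibitem{KM} J. Koll\'ar, S. Mori. Birational Geometry of Algebraic Varieties.
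{\em Cambridge Tracts in Math.} 134, Cambridge University Press (1998).

\bibitem{Ku} S. Kumar. An approach towards the Koll\'ar--Peskine problem via
the instanton moduli space. {\em Proc. Sympos. Pure Math.} 86 (2012),
217--225.

\bibitem{La} R. Lazarsfeld. Positivity in Algebraic Geometry II.
Springer--Verlag (2004).

\bibitem{MK} N. Mohan Kumar. Smooth degeneration of complete intersection
curves in positive characteristic. {\em Invent. Math.} 104 (1991), 313--319.

\bibitem{KPR} N. Mohan Kumar, C. Peterson, A. P. Rao. Degenerating families of
rank two bundles. {\em Proc. Amer. Math. Soc.} 131 (2003), 3681--3688.

\bibitem{Ro} V. A. Rokhlin. Two-dimensional submanifolds of four-dimensional
manifolds. {\em Funct. Anal. Appl.} 5 (1971), 39--48.

}
\end{thebibliography}

\end{document}
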